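\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cR}{{\cal R}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Riem}{{\rm Riem}}
\newcommand{\osc}{{\rm osc}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}

\title{Desingularisations of orbifolds with exceptional holonomy: the codimension four case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Many of the known manifolds with holonomy $G_2$ or ${\rm Spin}(7)$ are made by desingularising an orbifold \cite{J}. This paper is about the converse problem: what must be true of an orbifold if it is a limit of smooth manifolds of this kind? Along a singular stratum of codimension four the gluing constructions insert a family of ALE spaces, whose parameters make up a harmonic form on the stratum. It has long been expected, particularly in M-theory \cite{Ach,PW}, that there is no other way to remove such a singularity, provided the form is allowed to be multivalued. We prove that every desingularisation does produce such a form.

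Let $M_j$ be complete $n$-manifolds with torsion-free $G_2$-structures ($n=7$) or ${\rm Spin}(7)$-structures ($n=8$), converging in the pointed Gromov-Hausdorff sense to a space $X$. Let $\Sigma\subset X$ be a compact connected $(n-4)$-manifold. We suppose that near $\Sigma$ the space $X$ is a smooth Riemannian orbifold modelled on $\bR^{n-4}\times\bR^4/\Gamma$, where $\Gamma\neq 1$ acts freely on $S^3$. Along a subsequence the structures converge to a parallel structure on this orbifold. Hence $\Gamma\subset SU(2)$, and $\Sigma$ is associative or Cayley, and in particular oriented. Put $\Lambda=T^*\Sigma$ if $n=7$ and $\Lambda=\Lambda^2_+T^*\Sigma$ if $n=8$.

Let $\fh$ be the Euclidean space spanned by the ADE root system of $\Gamma$, and let $A$ be the finite group of automorphisms of this root system. Kronheimer's hyperk\"ahler ALE spaces $X_\xi$ asymptotic to $\bC^2/\Gamma$ are parametrised by their periods $\xi\in\cM=(\bR^3\otimes\fh)/A$. A section $\zeta$ of $(\Lambda\otimes\fh)/A$ can be regarded as an $|A|$-valued form in the sense of Almgren \cite{DS1}. We call it {\it harmonic} if it is H\"older continuous, lies in $W^{1,2}$ and satisfies $d\zeta=d^*\zeta=0$ almost everywhere. On the dense open set where its stabiliser is locally constant, $\zeta$ is then locally an ordinary smooth harmonic form. When $\Gamma=\{\pm1\}$ it is a ${\bf Z}/2$ harmonic form as studied by Taubes \cite{Tau}.

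\begin{thm}
Under these hypotheses $(\Lambda\otimes\fh)/A$ has a harmonic section $\zeta$ which is not identically zero. Moreover, after passing to a subsequence, there are numbers $\rho_j\to0$ such that every $t\in\Sigma$ is a limit of points $x_j\in M_j$ with
$$(M_j,\rho_j^{-2}g_j,x_j)\rightarrow T_t\Sigma\times X_{\zeta(t)}.$$
\end{thm}

Nothing is assumed about the topology of $M_j$, the rate of convergence or the existence of a fibration. One sequence of scales $\rho_j$ serves for the whole of $\Sigma$.

The theorem gives an obstruction. Let $\cR$ be the curvature term in the Weitzenb\"ock formula for $\Lambda$. It is the Ricci tensor of $\Sigma$ if $n=7$, and $\frac13{\rm Scal}-2W^+$ if $n=8$.

\begin{thm}
If $\cR\geq0$ in Theorem 1, then $\zeta$ is parallel and $\cR$ is nowhere positive definite. There is a compact $G_2$-orbifold, all of whose singularities are modelled on $\bR^3\times\bC^2/\{\pm1\}$, which is not a Gromov-Hausdorff limit of $G_2$-manifolds.
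\end{thm}

For example, the quotients of the Bryant-Salamon spinor bundles over $S^3$ and $S^4$ \cite{BS} by any $\Gamma$ acting on the fibres cannot be desingularised, since the zero section is a round sphere.

The closest earlier results go in the opposite direction. Joyce and Karigiannis \cite{JK} desingularise the quotient of a compact $G_2$-manifold by an involution, given a nowhere vanishing harmonic $1$-form on the fixed set, possibly twisted by a real line bundle. Combined with Theorem 2, this gives a necessary and sufficient condition when the fixed set has nonnegative Ricci curvature: each component must have a parallel line field. Other groups $\Gamma$, the ${\rm Spin}(7)$ case and branched forms are considered in \cite{Bar,Maj,Yan}, and multivalued harmonic objects also underlie Donaldson's adiabatic programme \cite{Don}. The general theory of non-collapsed limits \cite{CT,CN,JN} finds ALE spaces at small scales, but gives no equation relating those at different points of $\Sigma$. For Einstein orbifolds with {\it isolated} singularities there are obstructions due to Biquard \cite{Biq} and Ozuch \cite{Oz}; see also \cite{HO,Yao}. We know of no earlier proof that a harmonic form is necessary.

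Most of the work goes into one estimate. By taking a product with a circle it is enough to treat $n=8$. Write $\cC=\bR^4\times\bC^2/\Gamma$, with coordinates $(y,z)$, and call $\{z=0\}$ the axis. For $x$ in a ${\rm Spin}(7)$-manifold $(M,\Phi,g)$ let $r(x)$ be the largest $s$ such that $|\Riem|\leq s^{-2}$ on $B(x,s)$. This is a $1$-Lipschitz function, and its analogue on $\cC$ is $|z|$. Let $\sigma(x)$ be the pointed Gromov-Hausdorff distance from $(M,r(x)^{-2}g,x)$ to the set of spaces $(\cC,c)$ with $|z(c)|=1$. For a small $\epsilon$ put
$$K=\{x:\sigma(x)>\epsilon\}.$$
Thus $K$ is the set where $M$, seen at its own curvature scale, differs from the flat model.

\begin{thm}
Given $\Gamma$ and $\tau>0$, for each sufficiently small $\epsilon$ there are $\epsilon',C>0$ as follows. Suppose that $(M,p)$ is a complete torsion-free ${\rm Spin}(7)$-manifold which is $\epsilon'$-close to $(\cC,0)$, and that $\Vol(K\cap B(p,10))\leq E\leq\epsilon'$. Then there is a harmonic map $y:B(p,2)\to\bR^4$, within $\tau$ of the projection of $\cC$ to its axis, such that
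\begin{equation}\label{main}
\int_{B(p,1)}\left(|\nabla^2y|-C\right)_+^2\leq CE.
\end{equation}
\end{thm}

In a glued manifold $E$ is comparable to the squared $L^2$ norm of the periods, and the Hessian of $y$ measures their derivative. So (\ref{main}) is a Caccioppoli inequality for the periods, which makes sense before they have been defined.

The idea of the proof comes from the volume estimate of Chen and Donaldson \cite{CD}. They write an $L^2$ energy as the integral of a product of closed forms. Stokes' theorem then evaluates the energy of a region of unknown geometry from data on an almost flat neck around it, where the curvature decays faster than scaling predicts. We use the same device with the Hessian of a harmonic function in place of the curvature. Their principle that a bubble must carry homology also has a counterpart here: a non-flat $X_\xi$ has $\xi\neq0$, and this is why our limit $\zeta$ does not vanish.

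Theorem 3 is proved in Section 2. In Section 3 we deduce Theorem 1 by a blow-up argument, modelled on Almgren's passage from minimal currents to multivalued harmonic functions, and then prove Theorem 2. Section 4 contains some remarks.

\section{Proof of Theorem 3}

\subsection{Coordinates on the neck}

We use the standard theory of non-collapsed Ricci-flat limits \cite{And,CC}. Volumes converge, the metrics converge smoothly on the regular set, and so the functions $r$ converge. We also use the following case of the volume estimate of Cheeger and Naber \cite{CN}, valid on non-collapsed Ricci-flat balls:
\begin{equation}\label{vol}
\Vol\left(\{r<a\}\cap B(x,s)\right)\leq Ca^3s^5.
\end{equation}
In this section $\Psi$ denotes any quantity which can be made arbitrarily small by taking $\epsilon$, and then $\epsilon'$, small. A constant $C$ is allowed to depend on $\epsilon$ only when it multiplies a power of $E$. A small $\theta$ and then a large $L\gg\theta^{-3}$ will be fixed before $\epsilon$.

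Call $x'\in B(p,9)$ a {\it hole} if $\sigma(x')>2\epsilon$. At a hole $r(x')$ is as small as we like, if $\epsilon'$ is small. For a hole $x'$ and a point $x$ write $a=L^2r(x')$ and $D=a+d(x,x')$. Define
$$\lambda(x)=\frac1L\sup_{x'}\left(\frac{a^3}{D^2}-a^2\right)_+,\qquad
\delta(x,s)=\left(s+\sup_{x'}\frac{as}{(s+D)^2}\right)^{\gamma},$$
where $\gamma\in(0,1/2]$ depends only on $\Gamma$ and is determined in 2.3. The function $\lambda$ is $2/L$-Lipschitz, and $\lambda\geq Lr/2$ at a hole. Put $\ell=r+\lambda$ and $T=\{r\leq100\lambda\}\cap B(p,8)$.

\begin{lem}
We have $\Vol(T)\leq CE$ and
\begin{equation}\label{dini}
\int_{\ell(x)}^1\delta(x,s)\frac{ds}{s}\leq C .
\end{equation}
If $d(x,\tilde x)\leq\max(s,\tilde s)$ then, with an absolute constant $C$,
\begin{equation}\label{slow}
\delta(\tilde x,\tilde s)\leq C\max(s/\tilde s,\tilde s/s)^\gamma\,\delta(x,s).
\end{equation}
\end{lem}

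By compactness, $K$ contains a ball about each hole $x'$ whose radius is a fixed multiple of $r(x')$. Choose holes $x_i$, with $r_i=r(x_i)$, such that the balls $B(x_i,r_i)$ are disjoint and every hole $x'$ has $r(x')\leq2r_i$ and $d(x',x_i)\leq3r_i$ for some $i$. Then $\sum r_i^8\leq CE$. Each $x\in T$ satisfies $r(x)\leq Cr_i^3(r_i+d(x,x_i))^{-2}$ for some $i$. By (\ref{vol}), such points with $r_i+d(x,x_i)$ comparable to $s=2^mr_i$ fill a volume at most $Cr_i^9/s$. Summing over $m$ and $i$ bounds $\Vol(T)$.

Next, $as(s+D)^{-2}\leq(a/D)\min(s/D,D/s)$. If $a\leq2D^2$ this is at most $2s$. Otherwise $a^3/D^2\leq2L\lambda(x)$, and it is at most $(2L\lambda(x)/s)^{1/3}$. This gives (\ref{dini}), and (\ref{slow}) is immediate from the definition.

\begin{prop}
If $x\in B(p,8)$ is not a hole then $r(x)^2|\Riem(x)|\leq\Psi\,\delta(x,r(x))$.
\end{prop}

We assume this until 2.3, and use it to find coordinates.

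\begin{prop}
There is a map $F:B(p,7)\to\cC$, within $\Psi$ of the given Gromov-Hausdorff approximation, such that
$$|d(Fx,Fx')-d(x,x')|\leq\Psi\,(d(x,x')+\ell(x)+\ell(x')),\qquad \big||z(Fx)|-r(x)\big|\leq\Psi\ell(x).$$
On $\{r\geq\lambda/2\}$ it is a smooth embedding with
$$|F^*\Phi_{\cC}-\Phi|\leq\Psi,\qquad r|\nabla dF|\leq\Psi\,\delta(\cdot,r),$$
where $\Phi_\cC$ is a flat ${\rm Spin}(7)$-structure. The image of $\{r>\lambda\}$ contains $B(0,13/2)\cap\{|z|\geq1/10\}$.
\end{prop}

This is a construction of Reifenberg type (compare \cite{DT}). We first make local charts. Suppose $\ell(x)\leq s\leq\theta$. By (\ref{vol}) there is a point within $Cs$ of $x$ at which $r=s$. There $\lambda\leq2s$, so it is not a hole. Hence $B(x,200s)$ is $\Psi s$-close to a ball in $\cC$, and smoothly close on the part where $r\geq\theta^3s/2$. This part contains no holes either, since $L\gg\theta^{-3}$. By Proposition 1 and elliptic estimates, its curvature and the derivatives of its curvature are $O(\Psi\delta(x,s))$, in units of $s$.

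On the simply connected $\Gamma$-cover of this part we can therefore integrate an almost parallel coframe. We get a map to $\bR^8$ which is isometric up to an error of the same order. The deck group acts by Euclidean motions up to that error, and averaging makes the map exactly equivariant. So we have a Gromov-Hausdorff approximation $B(x,100s)\to\cC$ which on $\{r\geq\theta^3s\}$ is an embedding, isometric up to $\Psi\delta(x,s)$ in the scaled $C^2$ norm. Call a map {\it affine} if in such a chart it is induced by an equivariant affine map of $\bR^8$. Affine maps preserve the axis, and changes of chart are affine up to $\Psi\delta$.

Let $s_i=\theta^i$ and $W_i=\{\ell\leq s_i\}$. Start with the given approximation $F_0$, chosen to be smooth and nearly structure-preserving where $r\geq\theta^3$. Suppose that on the $s_i$-neighbourhood of $W_i$ the map $F_i$ is smooth where $r\geq\theta^3s_i$, with $s_i|\nabla dF_i|\leq m_i\delta(\cdot,s_i)$. Take a maximal $s_{i+1}$-separated set of points $x_b\in W_{i+1}$. In the chart of scale $s_{i+1}$ at $x_b$, Taylor's formula and averaging over $\Gamma$ give an affine map $A_b$ approximating $F_i$ on $\{r\geq s_{i+1}/10\}$. The scaled $C^2$ error is at most
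\begin{equation}\label{step}
C\theta m_i\,\delta(x_b,s_i)+\Psi\,\delta(x_b,s_{i+1}),
\end{equation}
with $C$ independent of $\theta$. Choose cut-off functions $\psi_b$ on $B(x_b,10s_{i+1})$, whose sum is at most $1$ and equals $1$ within $2s_{i+1}$ of $W_{i+1}$. Set
$$F_{i+1}=\sum\psi_bA_b+\Big(1-\sum\psi_b\Big)F_i.$$
The average is taken in local lifts. Where $r$ is too small for these to exist we use any one of the terms, since $F$ need not be continuous there.

Neighbouring maps $A_b$ differ by at most a multiple of (\ref{step}). So (\ref{slow}) gives $m_{i+1}\leq C\theta^{1-\gamma}m_i+\Psi$. Fixing $\theta$ with $C\theta^{1/2}\leq1/2$, we get $m_i\leq\Psi$ for all $i$. The process stops because $r$ has a positive lower bound, and we call the result $F$.

Near $x$ only the steps with $s_i\geq\ell(x)/20$ alter the map, and each changes its derivative by $\Psi\delta(x,s_i)$. By (\ref{dini}) the total change is $\Psi$. Thus all the $A_b$ are $\Psi$-close to isometries, and $|F-F_i|\leq\Psi s_i$. The estimates follow. Two points of $\{r\geq\lambda/2\}$ with the same image lie within $\Psi r$ of each other, and so coincide. The last assertion holds because $F=F_0$ where $\ell\geq20\theta$.

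\subsection{The main argument}

We compare $M$ with a smooth orbifold. The essential point is that the squared error is bounded by $CE$, with no loss.

\begin{prop}
There are a $\Gamma$-invariant ${\rm Spin}(7)$-structure $(\Phi_0,g_0)$ on the ball of radius $4$ in $\bR^8$, with uniform bounds on all derivatives, and a $C$-Lipschitz map $\pi:B(p,3)\to\cC$, within $\Psi$ of $F$ and with local Lipschitz lifts to $\bR^8$, such that
$$\|d\Phi_0\|_{C^2}+\|\Delta_{g_0}y^i\|_{C^2}\leq CE^{1/2},\qquad
\int|\Phi-\pi^*\Phi_0|^2+|g-\pi^*g_0|^2\leq CE.$$
\end{prop}

The proof has three steps.

{\it Filling in.} Let $w\in B(0,6)$ lie outside $F(\{r>\lambda\})$. Moving straight away from the axis, the last point we meet outside this open set is $F(x)$ for some $x$ with $r(x)=\lambda(x)$. So $w$ lies within $2\lambda(x)$ of the point $w_x$ of the axis below $F(x)$. Since $\lambda$ varies slowly, the same argument shows that the part of $B(w_x,20\lambda(x))$ with $|z|\geq2\lambda(x)$ is in the image. On the image in this ball, $F_*\Phi$ is within $\Psi\delta(x,\ell(x))$ of a constant $\Gamma$-invariant form.

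Take a cover of bounded multiplicity by such balls, patch these constant forms to $F_*\Phi$ by a partition of unity, and project to the manifold of ${\rm Spin}(7)$-forms. We get a smooth invariant structure $(\hat\Phi,\hat g)$ on the ball in $\bR^8$, within $\Psi$ of $\Phi_\cC$, which agrees with $F_*\Phi$ on the image of the complement of $T$. Each point $w$ is within $C\ell(x)$ of some $F(x)$ for which
\begin{equation}\label{grad}
|\nabla\hat\Phi(w)|\leq\Psi\,\delta(x,\ell(x))/\ell(x).
\end{equation}
In particular $|d\hat\Phi|\leq C/|z|$. By Lemma 1, $d\hat\Phi$ is supported in a set of volume at most $CE$.

{\it Harmonic coordinates.} Cut $\hat\Phi$ off to $\Phi_\cC$ near the boundary of $B(0,6)$, and let ${\rm id}+v$ be the $\hat g$-harmonic map with the identity as boundary value. It is equivariant, and $\|\nabla v\|_{L^2}\leq\Psi$. We claim that $|\nabla v|\leq\Psi$.

Write $\osc(f,s)$ for the $L^2$ mean oscillation of $f$ on $B(w,s)$. For $s\leq\ell(x)$, (\ref{grad}) gives $\osc(\hat g,s)\leq\Psi s/\ell(x)$. For larger $s$, (\ref{slow}) gives $s|\nabla\hat g|\leq\Psi\delta(x,s)(s/|z|)^{1+\gamma}$ on $B(w,s)$. As $|z|^{-3}$ is locally integrable, the Poincar\'e inequality gives $\osc(\hat g,s)\leq\Psi\delta(x,s)$. Hence $\int\osc(\hat g,s)\,ds/s\leq\Psi$, uniformly in $w$. Comparison with a constant coefficient equation (as in \cite{DK}) shows that, for a fixed small $\beta$,
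$$\osc(\nabla v,\beta s)\leq\tfrac12\osc(\nabla v,s)+C\,\osc(\hat g,s)\,(1+\|\nabla v\|_\infty).$$
Summing over scales gives $\|\nabla v\|_\infty\leq\Psi(1+\|\nabla v\|_\infty)$, which proves the claim.

We now use these coordinates, and absorb them into $F$. They change $|z|$ by a bounded factor only. To define $\pi$, multiply the $z$-component of $F$ by a function of $\lambda/r$ which vanishes for $r\leq\lambda$ and equals $1$ for $r\geq2\lambda$. Extend the $y$-component from $\{r\geq\lambda\}$ as a Lipschitz map. Then $\pi^*\hat\Phi=\Phi$ outside $T$.

{\it Smoothing.} Parametrise the structures near $\Phi_\cC$ by elements $u$ of the $43$-dimensional tangent space to its $GL(8,\bR)$-orbit. The formula for $d\hat\Phi$ and the gauge condition $\partial_\mu(\sqrt{\hat g}\,\hat g^{\mu\nu})=0$ together take the form
\begin{equation}\label{system}
Pu=\partial N(u)+(d\hat\Phi,0).
\end{equation}
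Here $P$ is a first order operator with constant coefficients, and $N$ is a smooth function vanishing to second order.

The symbol of $P$ is injective. Indeed the self-dual part of $u$ lies in a space of dimension $8$, and wedge product with a covector $\varsigma\neq0$ is injective on anti-self-dual forms. So the solutions of $\varsigma\wedge u=0$ are exactly the forms $\varsigma\wedge\iota_V\Phi_\cC$, and for these the gauge condition forces $V=0$. Let $G=(P^*P)^{-1}P^*$. Cut off $N$ so that it has a small global Lipschitz constant. Then $u\mapsto G\partial N(u)$ is a contraction of $L^q(\bR^8)$ for $q=3/2,\,2,\,20$.

Let $\chi$ be an invariant cut-off function, equal to $1$ on $B(0,9/2)$ and supported in $B(0,5)$. By (\ref{system}),
$$\chi u=G\partial N(\chi u)+G(\chi\,d\hat\Phi,0)+u_1,$$
where $u_1$ has norm $\Psi$ in these $L^q$ spaces, and is smooth with derivatives $O(\Psi)$ inside $B(0,9/2)$. Let $u_0$ be the solution of $u_0=G\partial N(u_0)+u_1$. Inside $B(0,9/2)$ it satisfies $P^*(Pu_0-\partial N(u_0))=0$. Difference quotients give a $W^{1,20}$ bound, and then Schauder estimates show that $u_0$ and its derivatives are $O(\Psi)$ in the interior. Let $\Phi_0$ be the corresponding structure.

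Take $q=3/2$ or $2$, so that the conjugate exponent $q'$ is less than $4$. Hardy's inequality in the variable $z$ gives
$$\int\chi|d\hat\Phi||f|\leq CE^{1/q}\big\|f/|z|\big\|_{q'}\leq CE^{1/q}\|\nabla f\|_{q'}.$$
By duality $\|G(\chi\,d\hat\Phi,0)\|_q\leq CE^{1/q}$, and therefore $\|\chi u-u_0\|_q\leq CE^{1/q}$. The case $q=2$, with Lemma 1, is the integral estimate in the proposition. The case $q=3/2$ shows that $Pu_0-\partial N(u_0)$ is $O(E^{2/3})$ in $W^{-1,3/2}$ in the interior. All its derivatives are bounded, so by interpolation it is $O(E^{1/2})$ in $C^2$. This completes the proof of Proposition 3.

\medskip

We can now apply Stokes' theorem. Let $f_0$ be one of the coordinates $y^i$, and let $f$ be the harmonic function on $B(p,3)$ with the same boundary values as $\pi^*f_0$. These four functions make up the map $y$ of the theorem. Put $k=|\Phi-\pi^*\Phi_0|+|g-\pi^*g_0|$. Pull-back by $\pi$ commutes with $d$, and it commutes with the algebraic operations of the two structures up to an error $O(k)$. Thus $d*d\pi^*f_0=d(O(k))+O(E^{1/2})$, and so
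$$\|d(f-\pi^*f_0)\|_2^2\leq CE.$$
With the gradient estimate, this shows that $f$ is uniformly close to $\pi^*f_0$ on $B(p,2)$. It also shows that the $3$-form
$$\beta=\iota_{\nabla f}\Phi-\pi^*(\iota_{\nabla f_0}\Phi_0)$$
has $\|\beta\|_2^2\leq CE$.

Since $\Phi$ is parallel, $d\iota_{\nabla f}\Phi$ is the result of letting the endomorphism $\nabla^2f$ act on $\Phi$. This action maps trace-free symmetric tensors isomorphically onto anti-self-dual $4$-forms \cite[Ch.~10]{J}. So $d\iota_{\nabla f}\Phi$ is anti-self-dual, and its norm is a constant multiple of $|\nabla^2f|$. The torsion of $\Phi_0$ is determined by $d\Phi_0$, so $d\iota_{\nabla f_0}\Phi_0$ is bounded and is anti-self-dual up to $O(E^{1/2})$. Hence $|(d\beta)^+|\leq C(k+E^{1/2})$. For a cut-off function $\chi$,
\begin{align*}
\int\chi^2|d\beta|^2&=2\int\chi^2|(d\beta)^+|^2-\int\chi^2d\beta\wedge d\beta\\
&=2\int\chi^2|(d\beta)^+|^2+2\int\chi\,d\chi\wedge\beta\wedge d\beta\ \leq\ CE+\frac12\int\chi^2|d\beta|^2 .
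\end{align*}
As $|\nabla^2f|\leq C(1+|d\beta|)$, Theorem 3 follows. No information about the inside of $T$ has been used, apart from its volume.

\subsection{Curvature decay}

It remains to prove Proposition 1. Put $h=r^2|\Riem|\leq1$. We claim that there is an $R$, depending only on $\Gamma$, such that if $\sigma(x)$ is small enough then
\begin{equation}\label{half}
h(x)\leq\tfrac12\sup\{h(x'):\ d(x,x')\leq Rr(x),\ r(x')\geq r(x)/R\}.
\end{equation}
If not, take counterexamples with $R\to\infty$ and $\sigma\to0$, scale so that $r(x)=1$, and divide the curvature by $h(x)$. By elliptic estimates we get in the limit a non-zero tensor $W$ on $\bR^8\setminus\{z=0\}$ with $|W|\leq2|z|^{-2}$. It is closed and coclosed as a vector-valued $2$-form. Cutting off at $|z|=a$ produces an error $O(a)$, so these equations hold across the axis. Thus $W$ is harmonic on $\bR^8$. Its averages over large balls tend to zero, so $W=0$, a contradiction.

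Starting from $x$, apply (\ref{half}) repeatedly until we reach a point $x'$ which is a hole or lies outside $B(p,9)$. If this never happens then $h(x)=0$. Otherwise suppose it takes $m$ steps. The previous point has $\sigma\leq2\epsilon$, so $h(x')\leq\Psi$ and $h(x)\leq2^{-m}\Psi$. For a constant $R'$ depending only on $R$,
$$r(x)+r(x')+d(x,x')\leq R'^{\,m}\min(r(x),r(x')).$$
If $x'$ is outside $B(p,9)$ this gives $R'^{-m}\leq r(x)$. If $x'$ is a hole it gives $R'^{-2m}\leq L^4ar(x)(r(x)+D)^{-2}$. The proposition follows with $\gamma=\min(1/2,\log2/(2\log R'))$.

\section{Proof of Theorem 1}

We start by stating what we need about ALE spaces. Isomorphisms are required to preserve each of the three K\"ahler forms, which we write together as $\omega_\xi$.

\begin{prop}[Kronheimer \cite{K}; see \cite{Ban} for orbifolds]
The complete hyperk\"ahler $4$-orbifolds which are ALE with group $\Gamma$ are the spaces $X_\xi$, for $\xi\in\bR^3\otimes\fh$. Two of them are isomorphic exactly when the parameters lie in one $A$-orbit. The space $X_0$ is the flat cone, $X_{c^2\xi}$ is $X_\xi$ scaled by $c$, and $X_\xi$ varies continuously with $\xi$, smoothly away from its singular points. The real second homology of the regular part of $X_\xi$ is the orthogonal complement in $\fh$ of the roots annihilated by $\xi$. Its intersection form is minus the inner product, and on it the periods of $X_\xi$, and of nearby $X_{\xi'}$, are given by $\xi$ and $\xi'$.
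\end{prop}

By compactness of the unit sphere in $\cM$, each $X_\xi$ is close to the cone outside a {\it core} of diameter at most $C|\xi|^{1/2}$. By volume comparison, a pointed limit of spaces $X_{\xi_i}$ has asymptotic volume ratio at least $1/|\Gamma|$. Equality requires that $\xi_i$, and the distances from the base points to the cores, stay bounded. We fix $\epsilon$ so small that $\sigma>2\epsilon$ somewhere in each $\bR^4\times X_\xi$ with $|\xi|=1$. Then the volume of $K$, per unit volume of the $\bR^4$ factor, is comparable to $|\xi|^2$.

Take $n=8$. Scale $X$ so that its orbifold charts of radius $20$ along $\Sigma$ are very close to flat. Let $E=E_j$ be the volume of the part of $K\subset M_j$ within distance $15$ of $\Sigma$. This part converges into $\Sigma$, so $E\to0$. It contains a neighbourhood of the point where $r$ is least, so $E>0$. We define
$$\rho=\rho_j=E^{1/4}.$$
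Theorem 3 applies, with this same $E$, near every point of $\Sigma$.

For the time being we work near one point. The maps $y=y_j$ converge to an invariant harmonic map on the orbifold chart, which restricts to a coordinate system on $\Sigma$. We use it to identify a small ball in $\bR^4$ with a ball in $\Sigma$, over which we trivialise $\Lambda$. Put $\eta=(|\nabla^2y|-C)_+$, so that $\int\eta^2\leq C\rho^4$. The notation $o(1)$ refers to $j\to\infty$, uniformly in the points concerned.

Let $S_t=y^{-1}(t)\cap\overline B(p,1/2)$, and let $x_t$ be a point of $S_t$ where $r$ is least. Define $s(t)$ to be the smallest $s\geq\rho$ such that, for all $s'\in[s,1/4]$,
\begin{equation}\label{stop}
{\rm (a)}\ \ \frac{\Vol B(x_t,s')}{\Vol B_{\bR^8}(s')}\leq\frac1{|\Gamma|}+\frac1{|\Gamma|^2},\qquad
{\rm (b)}\ \ s'^{-6}\int_{B(x_t,s')}\eta^2\leq\rho^{1/4}.
\end{equation}
Then $s(t)=o(1)$.

\begin{lem}
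Suppose that $t_j\to t$ and $s(t_j)\leq s_j\to0$. Then a subsequence of $(M_j,s_j^{-2}g_j,x_{t_j})$ converges to $T_t\Sigma\times X_\xi$, and $(y-t_j)/s_j$ converges to the projection. Both $|\xi|$ and the distance from the base point to the core are at most $C$. If $s_j/s(t_j)\to\infty$ then $\xi=0$ and the base point is on the axis. If equality holds in {\rm (a)} at $s_j$ then $|\xi|\geq C^{-1}$.
\end{lem}

The functions $\langle\nabla y^k,\nabla y^l\rangle$ and $\Phi(\nabla y^1,\dots,\nabla y^4)$ have gradient $O(1+\eta)$. By (b) and the Poincar\'e inequality, their averages on $B(x_{t_j},s')$ and $B(x_{t_j},2s')$ differ by $O(s'+\rho^{1/8})$. There are $O(|\log\rho|)$ dyadic scales, so at scale $s_j$ these functions converge to their values at $t\in\Sigma$. The scaled Hessian of $y$ tends to zero in $L^2$. Hence the limit splits as $T_t\Sigma\times N$ \cite{CC}, with a Cayley first factor, and the regular part of $N$ is hyperk\"ahler. The tangent cones of $N$ are flat, so its singularities are isolated. Its curvature is in $L^2$ by \cite{JN}. So $N$ is an ALE orbifold \cite{BKN}.

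By (a) and volume monotonicity, the group at infinity has order $|\Gamma|$. If $s_j/s(t_j)\to\infty$ then the volume ratio of the limit is $1/|\Gamma|$ at every scale, so $N$ is a flat cone based at its vertex. There are finitely many such cones, so by continuity in the scale this cone is always $\bC^2/\Gamma$. It follows that $N=X_\xi$ in general. The set of all these limits is compact, which gives the upper bounds.

Finally, suppose that equality holds in (a) and $\xi=0$. Then the base point is not the vertex. But $S_{t_j}$ passes near every regular point of $N$, and this contradicts the choice of $x_{t_j}$. Compactness now gives the lower bound.

\medskip

One consequence is that, for each fixed $R$ and large $j$,
\begin{equation}\label{contain}
K\cap y^{-1}B(t,Rs(t))\subset B(x_t,C(1+R)s(t)).
\end{equation}
Otherwise we could rescale by the distance from $x_t$ to an offending point and obtain $\cC$, with that point converging to a regular point. The same argument locates $x_{t'}$ in this ball when $|t-t'|\leq Rs(t)$.

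Call $t$ {\it bad} if equality holds in (b) at $s(t)$, and {\it good} otherwise. For good $t$ choose (measurably) a parameter $\xi$ such that the geometry at scale $s(t)$ is $o(1)$-close to $T_t\Sigma\times X_\xi$, and put
$$\zeta_j(t)=(s(t)/\rho)^2\xi\in\cM.$$
Either $s(t)=\rho$ or equality holds in (a). So $s(t)^2$ is comparable to $\rho^2(1+|\zeta_j(t)|)$. By (\ref{contain}),
\begin{equation}\label{compare}
C^{-1}|\zeta_j(t)|^2-o(1)\leq\frac{\Vol(K\cap y^{-1}B(t,s(t)))}{E\,s(t)^4}\leq C|\zeta_j(t)|^2+o(1).
\end{equation}
If $t$ is good and $|t-t'|\leq Rs(t)$, then $s(t')\geq C^{-1}s(t)$. This is clear if $s(t)=\rho$. In the other case $S_{t'}$ contains a point of $K$ with $r\geq C^{-1}s(t)$, and we apply (\ref{contain}) at $t'$. If $t'$ is also good, it follows that $\zeta_j(t')$ is within $o(1+|\zeta_j(t)|)$ of $\zeta_j(t)$.

\begin{lem}
There are Lipschitz functions $\kappa_j$ with values in $[0,1]$, vanishing near the bad points, such that $\kappa_j\to1$ in measure and $(1+|\zeta_j|)|\nabla\kappa_j|\to0$ in $L^{3/2}$. The measures $E^{-1}y_*({\rm vol}|_K)$ and $\kappa_j^2|\zeta_j|^2dt$ are bounded, and their weak limits are comparable.
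\end{lem}

By Vitali's lemma we can cover the bad set by balls $B(t_i,Cs_i)$, where $t_i$ is bad, $s_i=s(t_i)$, and the balls $B(x_{t_i},s_i)$ are disjoint. Then $\sum s_i^6\leq C\rho^{15/4}$, and $\rho\leq s_i\leq C\rho^{5/8}$. Let $\kappa_j$ cut off these balls in the usual way. At good points of the doubled balls $1+|\zeta_j|\leq Cs_i^2/\rho^2$. So
$$\int\big((1+|\zeta_j|)|\nabla\kappa_j|\big)^{3/2}\leq C\rho^{-3}\sum s_i^{11/2}\leq C\rho^{1/4}.$$
Also $\sum s_i^4\to0$. By (\ref{contain}), the part of $K$ lying over any fixed enlargements of these balls has volume at most $C\sum s_i^8\leq C\rho^5=o(E)$. Outside suitable enlargements, $\kappa_j=1$ on $B(t,s(t))$. The last assertion follows by summing (\ref{compare}) over a cover.

\medskip

We next see how the slices vary. On $\{\kappa_j>0\}$ define, with $s=s(t)$ and a large fixed $R$,
$$e_j(t)^2=(1+|\zeta_j(t)|)^2+\rho^{-4}\int_{S_t}\eta^2+\rho^{-4}s^{-4}\int_{B(x_t,Rs)}\eta^2,$$
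and put $e_j=0$ elsewhere. By Theorem 3, (\ref{compare}), the co-area formula and the slow variation of $s(t)$, the functions $e_j$ are bounded in $L^2$. Let $e$ be a weak limit.

By the {\it thick part} we mean the part of $B(x_t,Rs/2)$ where $r$ exceeds some fixed small multiple of $s$. There $y$ is a submersion. Let $V_k$ be the horizontal lifts of the coordinate vector fields, and let $\omega_t$ be the $2$-form on $S_t$, with values in $\Lambda^2T^*_t\Sigma$, whose components are $\iota_{V_l}\iota_{V_k}\Phi$. After scaling by $s^{-2}$ it is $o(1)$-close to the triple of the model. Because $\Phi$ is parallel, the quantities
\begin{equation}\label{small}
{\cal L}_{V_k}\omega_t,\qquad d\omega_t,\qquad[V_k,V_l]
\end{equation}
are linear in $\nabla^2y$. The Hessian satisfies an equation $\nabla^*\nabla(\nabla^2y)=\Riem*\nabla^2y$. So on the thick part the quantities (\ref{small}) and their scaled derivatives are $O(\rho^2e_j/s^2)$. By (b), they are also $o(1/s)$.

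For $\xi\neq0$ let $\Omega\subset X_\xi$ be the core with small balls about the singular points removed. We choose it to be invariant under the compact group ${\rm Aut}(X_\xi)$. It has the following rigidity property:
\begin{quote}
If $\Omega$ embeds in $X_{\xi_i}$, with the triples converging to $\omega_\xi$ in $C^3$, then $\xi_i\to\xi$ in $\cM$ and the embeddings approach automorphisms of $X_\xi$.
\end{quote}
Indeed a pointed limit $N$ of the $X_{\xi_i}$ contains an isomorphic copy of the interior of $\Omega$. By analytic continuation this extends to an orbifold covering $X_\xi\to N$. Comparing volume growth, the covering is an isomorphism and the $\xi_i$ are bounded.

\begin{lem}
Each sufficiently small neighbourhood $U\subset\cM$ of $\xi\neq0$ supports a continuous function $\chi\geq0$, with $\chi(\xi)>0$, as follows. For $b\geq1$ there are locally Lipschitz functions $\chi_{j,b}$ on $\{\kappa_j>0\}$, vanishing unless $\zeta_j/b\in U$, with
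$$\chi_{j,b}=\chi(\zeta_j/b)+o(1),\qquad|\nabla\chi_{j,b}|\leq C_\chi\,e_j/b.$$
\end{lem}

For small $\delta_0>0$ set
$$\chi(\xi')=\Big(\delta_0-\inf_\iota\|\iota^*\omega_{\xi'}-\omega_\xi\|_{C^3(\Omega)}\Big)_+,$$
where $\iota$ runs over the embeddings of $\Omega$ in $X_{\xi'}$. By rigidity $\chi$ is supported in $U$, and the embeddings which matter stay uniformly away from the singular points. So $\chi$ is continuous. Define $\chi_{j,b}(t)$ by the same formula, using embeddings in the thick part of $S_t$ and the $\Lambda$-components of $\omega_t/b\rho^2$. Smooth convergence on the thick part gives the first estimate. Moving an embedding to nearby slices by the flows of the $V_k$, and using the bound on (\ref{small}), gives the second.

\medskip

Write $\chi_j=\chi_{j,1}$. Take finitely many functions $\chi$, supported in $\{1/2<|\xi|<2\}$, whose positivity sets cover the unit sphere. Let $N_j$ be the supremum of $b\chi_{j,b}$ over these functions and over $b\geq1$. Then $1+N_j$ is comparable to $1+|\zeta_j|$, and $|\nabla N_j|\leq Ce_j$. By Lemma 3, the functions $\kappa_jN_j$ and $\kappa_j\chi_j$ are bounded in $W^{1,3/2}$, which embeds in $L^{12/5}$.

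Countably many functions $\chi$ separate the points of $\cM$. So along a subsequence $\zeta_j$ converges almost everywhere to a map $\zeta$, and $\kappa_j|\zeta_j|\to|\zeta|$ in $L^2$. By Lemma 3,
\begin{equation}\label{mass}
\lim E^{-1}y_*({\rm vol}|_K)\ \mbox{ is comparable to }\ |\zeta|^2dt.
\end{equation}
Each $\chi(\zeta)$ is in $W^{1,3/2}$, and $|\zeta|$ is dominated by a function in that space. Hence $\zeta$ is continuous on almost every line parallel to a coordinate axis.

The equation for $\zeta$ comes from $d\Phi=0$. Let $\fh_\xi\subset\fh$ be the subspace fixed by the stabiliser of $\xi$ in $A$. The orthogonal projection $\Pi_\xi$ onto $\bR^3\otimes\fh_\xi$ is a well defined function near $\xi$ in $\cM$.

\begin{lem}
Given $\xi\neq0$ and $\delta_1>0$, there are a neighbourhood $U$ of $\xi$ and, for large $j$, smooth $\fh_\xi$-valued $2$-forms $P_j$ near $\{\kappa_j>0,\ \zeta_j\in U\}$, such that on this set
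$$P_j=\Pi_\xi\zeta_j+o(1),\qquad|\nabla P_j|\leq Ce_j,\qquad|dP_j|\leq\delta_1e_j.$$
The constant $C$ does not depend on $\xi$.
\end{lem}

A unit vector in $\fh_\xi$ is a homology class of the regular part of $X_\xi$, invariant under ${\rm Aut}(X_\xi)$. Its Poincar\'e dual has an anti-self-dual $L^2$ harmonic representative of norm $1$. The annuli around the singular points, and at the edge of the core, have no real cohomology in degree $2$. So we can cut off this representative using primitives there. After averaging we get an invariant closed form $\alpha$, supported in the interior of $\Omega$, with $\|\alpha\|_2\leq C$ independently of $\xi$. It is enough to construct the corresponding component of $P_j$.

Cover the set in question by balls of radius $\rho$, with centres $t_a$ in the set and with bounded multiplicity. Embed $\Omega$ almost isomorphically in $S_{t_a}$, at scale $\rho$. Extend this to a product $B(t_a,2\rho)\times\Omega\subset M_j$ by lifting rays horizontally. Then $\alpha$ pulls back to a closed form $\alpha_a$ on the product. Put
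$$Q_a=\rho^{-2}y_*(\Phi\wedge\alpha_a),\qquad Q_a'(t)=\rho^{-2}\int_{S_t}\omega_t\wedge\alpha_a.$$
The form $Q_a$ is closed. By Proposition 4, $Q_a'$ is within $o(1)$ of the required component of $\Pi_\xi\zeta_j$.

The coordinate fields of the product differ from the $V_k$ by vertical fields $w_k$. These come from integrating the brackets in (\ref{small}), so they are both $O(\rho e_j)$ and $o(1)$. The restriction of $\iota_{V_k}\Phi$ to a slice vanishes in the model, so it is $o(1)$. Every term of $Q_a-Q_a'$ contains a factor $w_k$, and either a second such factor or this restriction. Thus $Q_a-Q_a'=o(\rho e_j)$, with gradient $o(e_j)$.

In differentiating $Q_a'$, the term $d\iota_{w_k}\omega_t$ integrates to zero against $\alpha_a$, and the term $\iota_{w_k}d\omega_t$ contributes $o(e_j)$. The remaining term, ${\cal L}_{V_k}\omega_t$, contributes at most
$$C\rho^{-2}\|\alpha\|_2\,\|\nabla^2y\|_{L^2(\Omega\subset S_t)}\leq Ce_j,$$
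with $C$ independent of $\xi$.

By rigidity, two overlapping embeddings differ by an automorphism and an isotopy, which is as small as we like if $U$ is small. So on a slice $\alpha_a-\alpha_{a'}$ is the derivative of a small compactly supported $1$-form. Stokes' theorem and the bound on $d\omega_t$ show that $|Q_a'-Q'_{a'}|$ is an arbitrarily small multiple of $\rho e_j$. Patching the closed forms $Q_a$ by a partition of unity, with gradients $O(1/\rho)$, proves the lemma.

\medskip

Take $\chi$ supported in $U$ and put $f_j=\kappa_j\chi_j$. Both $f_j$ and $f_jP_j$ are uniformly bounded, and bounded in $W^{1,3/2}$. So we can pass to the weak limit in
$$f_j^2\nabla P_j=f_j\nabla(f_jP_j)-f_jP_j\nabla f_j.$$
We find that on $\{\chi(\zeta)>0\}$ the form $\Pi_\xi\zeta$ is locally absolutely continuous along almost every coordinate line, and that
\begin{equation}\label{limit}
|\nabla\Pi_\xi\zeta|\leq Ce,\qquad|d\,\Pi_\xi\zeta|\leq\delta_1e.
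\end{equation}
For each $\delta_1$, cover each orbit type in $\cM\setminus\{0\}$ by countably many sets $\{\chi>0\}$ centred at points of that type. At $\xi=0$ we have $\Pi_\xi=0$, and (\ref{limit}) is trivial.

Along almost every coordinate line, lift $\zeta$ continuously to $\bR^3\otimes\fh$. We show by induction on the order of the stabiliser that the lift is locally absolutely continuous, with speed at most $Ce$. Near a given point, choose $\xi$ with the same stabiliser. Then $\Pi_\xi\zeta$ is absolutely continuous. The continuous function $(1-\Pi_\xi)\zeta$ vanishes where the stabiliser is that of $\xi$, and on the complementary open set the inductive hypothesis applies. So it too is absolutely continuous, and its derivative vanishes almost everywhere on its zero set. This completes the induction.

Thus $\zeta\in W^{1,2}$, and $\nabla\zeta=\nabla\Pi_\xi\zeta$ almost everywhere on the set where $\zeta$ is near $\xi$ and has its orbit type. Letting $\delta_1\to0$ in (\ref{limit}) gives $d\zeta=0$. Since $\zeta$ is self-dual, $d^*\zeta=0$ as well.

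To prove continuity we use two results about multivalued maps. First, the graph of a Lipschitz multivalued map is a current without boundary \cite{DS2}, and $W^{1,2}$ maps can be approximated by Lipschitz ones \cite{DS1}. So the usual integration by parts formulae for $2\times2$ minors of the derivative remain valid. In particular the Weitzenb\"ock identity holds in integral form. Second, for a Dirichlet minimiser $w$ on a $4$-ball there is a constant $\beta\in(0,1)$, depending only on the number of values and the target, with
$$\int_{B_a}|\partial w|^2\leq\frac{a}{2+\beta}\int_{\partial B_a}|\partial_{\rm tan}w|^2$$
\cite[Prop.~3.10]{DS1}.

Work in normal coordinates and radial gauge, and let $w$ be the minimiser with the boundary values of $\zeta$. For the Euclidean operators, the integral of $|\partial w|^2-|dw|^2-|d^*w|^2$ depends only on the boundary values. The equation for $\zeta$ differs from the Euclidean one by $O(a^2|\partial\zeta|+a|\zeta|)$, and $\zeta\in L^4$. So $I(a)=\int_{B_a}|\partial\zeta|^2$ satisfies
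$$(1-Ca^2)I(a)\leq\frac{a}{2+\beta}I'(a)+Ca^4.$$
Hence $I(a)\leq Ca^{2+\beta}$, and $\zeta$ is H\"older continuous by Morrey's lemma.

Now cover $\Sigma$ by finitely many charts, and let $\zeta,\zeta'$ be the sections obtained from two of them, $y$ and $y'$. By (\ref{mass}) they have the same support on the overlap. By Egorov's theorem, (\ref{compare}) and the $L^{12/5}$ bound, we can discard an arbitrarily small proportion of $K$ so that at every remaining point $x$ both $y(x)$ and $y'(x)$ are good, and $\zeta_j,\zeta_j'$ are close to $\zeta,\zeta'$ there. Both then describe the geometry around $x$ at scale $\rho$. The two identifications of the flat factor with $T\Sigma$ agree, by the argument of Lemma 2 applied to $\langle\nabla y^k,\nabla y'^{\,l}\rangle$. So $\zeta=\zeta'$ by Proposition 4, and we have a global harmonic section.

The measure $E^{-1}{\rm vol}|_K$ has total mass $1$, so (\ref{mass}) shows that $\zeta\not\equiv0$. The statement about rescaled limits holds for almost every $t$ by construction. It holds for every $t$ by continuity of $\zeta$ and a diagonal argument.

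If $n=7$, apply this to $M_j\times S^1$, with circle coordinate $\phi$. We get a multivalued family of $1$-forms on $\Sigma$ with $d^*\zeta=0$ and $\partial_\phi\zeta=*d\zeta$. The integral of $\langle\partial_\phi\zeta,*d\zeta\rangle$ over $\Sigma\times S^1$ is zero, by integration by parts. So $\zeta$ is independent of $\phi$ and is harmonic on $\Sigma$. This finishes the proof of Theorem 1.

\medskip

For Theorem 2 we use the Weitzenb\"ock identity
$$\int_\Sigma|\nabla\zeta|^2+\langle\cR\zeta,\zeta\rangle=0.$$
If $\cR\geq0$, then $\zeta$ is parallel, has constant non-zero length, and is annihilated by $\cR$ everywhere.

To construct the example, consider the quintic threefolds $Y_c$ given by
$$x_0^3(x_1^2+\dots+x_4^2)+x_0^2f_3+x_0f_4+f_5=c\,x_0^5,$$
where the $f_m$ are generic real forms of degree $m$ in $x_1,\dots,x_4$. By Bertini's theorem $Y_0$ has a single node and $Y_c$ is smooth for small $c>0$. In local coordinates compatible with complex conjugation, $Y_c$ is $\sum w_i^2=c$. So its real locus has a small $3$-sphere $L_c$ as a component. Complex conjugation is an isometry of the Ricci-flat metric in the hyperplane class.

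By Hein and Sun \cite[Appendix A]{HS}, these metrics, rescaled around the vanishing cycle, converge smoothly as $c\to0$ to the Stenzel metric on the affine quadric. The sphere $L_c$ converges to a compact fixed set of an antiholomorphic isometric involution of that metric. Such involutions have the form $w\mapsto B\bar w$ with $B\in O(4)$, and the fixed set is compact and non-empty only for $B=1$. So the limit is the round zero section, and $L_c$ has positive Ricci curvature for small $c$.

Divide $Y_c\times S^1$ by complex conjugation combined with a reflection of the circle. The result is a compact $G_2$-orbifold with singularities of the stated type, and $L_c$ is a component of its singular set. By the first part of the theorem it is not a limit of $G_2$-manifolds.

\section{Discussion}

\begin{enumerate}
\item The proof shows more than the existence of some points $x_j$ with the stated limit. All but a vanishing proportion of $K$ is described by $\zeta$, and the volume of $K$ is distributed along $\Sigma$ comparably to $|\zeta|^2$.

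\item We have proved convergence of $\zeta_j$ almost everywhere and in $L^2$, not uniform convergence. In particular we do not claim that $M_j$ is fibred by ALE spaces over the whole of the set where $X_{\zeta(t)}$ is smooth. That would follow from a Liouville theorem excluding the bad points of Section 3, together with a pointwise bound on $\zeta_j$.

\item Theorem 1 is a necessary condition, and we say nothing new about sufficiency. It allows $\zeta$ to vanish or branch. When $\Gamma=\{\pm1\}$ the zero set has Hausdorff codimension at least two \cite{Tau}, and the problem of gluing near it is discussed in \cite{JK,Yan}.

\item The compactness of $\Sigma$ enters through the use of a single normalising constant $E$ in all the charts. If a stratum runs into deeper singularities then the volume of $K$ could concentrate there, and our argument does not cover that case.

\item In Section 2 the holonomy is used to obtain the first order system (\ref{system}) and the anti-self-duality of $d\iota_{\nabla f}\Phi$. We do not know whether any version of Theorem 3 holds for general Einstein metrics.
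\end{enumerate}

\end{document}
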